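# The localization length of weak pseudo-random potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the discrete Schrödinger operator with the deterministic potential $\lambda f(\alpha n^\nu)$, where $f$ is periodic and $\nu>1$ is not an integer. Griniasty and Fishman predicted in 1988 that, for $\nu\ge2$ and weak coupling, such a potential has the localization length of an independent random potential with the same variance. We prove this, with the exact constant and in mean over the energy, for $2<\nu<3$ and also for $1<\nu<2$. The result holds for every $\alpha\neq0$ and every centered $f$ with an absolutely convergent Fourier series. For $\nu>3$ we obtain the formula up to an error which tends to zero as $\nu\to\infty$. The formula also holds for the skew-shift after averaging over the frequency. The proofs need neither mixing nor, for $\nu<3$, a Gaussian limit.

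## 1 Introduction

The localization length is the basic quantity in the theory of one-dimensional disordered media, and its size at weak disorder is a classical subject; see Thouless (1979), Kappus and Wegner (1981) and Derrida and Gardner (1984). A rigorous treatment can be found in Pastur and Figotin (1992). Consider
$$
(Hu)_n=u_{n+1}+u_{n-1}+\lambda v_nu_n. \tag{1.1}
$$
If the $v_n$ are i.i.d., bounded and centered with variance $\sigma^2$, then the Lyapunov exponent, which is the inverse localization length, satisfies
$$
L_\lambda(E)\sim\lambda^2\,\Gamma(E)\quad(\lambda\to0),\qquad \Gamma(E):=\frac{\sigma^2}{2(4-E^2)}, \tag{1.2}
$$
for $0<|E|<2$. Versions of this formula are known for potentials generated by strongly mixing dynamics, e.g. Chulaevsky and Spencer (1995) and Bourgain and Schlag (2000).

We ask whether (1.2) persists when there is no mixing at all. The standard test case is
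$$
v_n=\cos(\pi\alpha n^\nu). \tag{1.3}
$$
From numerical work and perturbation theory, Griniasty and Fishman (1988) concluded that for $\nu\ge2$ this sequence localizes like a random one; see also Brenner and Fishman (1992). The range $1<\nu<2$ is less transparent. Thouless (1988) explained localization there through the slowly varying period of the potential. The localization length in this range is still described as longer than that of the random model, e.g. by Tessieri et al. (2021).

The rigorous results concern positivity of $L_\lambda$ more than its value. For the cosine and $1<\nu<2$, Bourgain (2000) proved that $L_\lambda(E)>0$ outside a set of energies whose measure vanishes with $\lambda$. Krüger (2010) showed that for non-integer $\nu$ the exponent is an average, over the frequency, of exponents of skew-shifts. Krüger (2011) proved a bound $L_\lambda\ge c\lambda^2$ at most energies for skew-shifts of large dimension, with $\lambda$ bounded below in terms of the dimension. For the quadratic skew-shift at zero energy, Han, Lemm and Schlag (2020) found the first terms of a perturbation series to be consistent with the order $\lambda^2$, and they proposed to study the frequency average. Jian, Shi and Yan (2026) recently obtained localization at all couplings for quadratic phases and monotone sampling functions with a jump, a class which excludes the cosine. We know of no proof of (1.2) for (1.3), for any value of $\nu$.

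Our main contribution is such a proof, *in mean over the energy, for all non-integer $\nu\in(1,3)$*. It is stated as Theorem 3.1. For $\nu>3$ our result is weaker: Theorem 3.2 gives (1.2) only up to an error which is small when $\nu$ is large.

The difficulty is that on $N\asymp\lambda^{-2}$ sites all orders of perturbation theory contribute. In the random case they are summed by a diffusion approximation, because the discrete Fourier transforms of the potential are asymptotically Gaussian. For $2<\nu<3$ these transforms are theta sums, whose limit laws are not Gaussian; see Marklof (1999) and Cellarosi and Marklof (2016). We therefore do not identify a limit process. We show by a symmetry argument that the mean logarithm of the transmission amplitude is asymptotically independent of the quasi-momentum. A sum rule then gives its value.

Section 2 introduces the models and Section 3 states the main results. Section 4 presents the finite-volume estimates behind them, and Section 5 collects the conclusions. The proofs are given in the supplemental material.

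## 2 Models for pseudo-random potentials

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$. We use $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the $L^p$ norm and $\mathbf 1$ for the identity matrix. Throughout, $0<\lambda\le1$ and the following assumption is in force.

**Assumption 2.1.** *The function $f(x)=\sum_{h\neq0}f_he(hx)$ is real, $\|f\|_A:=\sum_h|f_h|<\infty$, and $\sigma^2:=\sum_h|f_h|^2>0$.*

This covers the cosine and every nonzero centered Lipschitz function. The transfer matrices of (1.1) are
$$
M_n(E)=\begin{pmatrix}E-\lambda v_n&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}E-\lambda v_1&-1\\1&0\end{pmatrix}.
$$
We list three models, in order of increasing randomness. The one of interest is deterministic:
$$
v_n=f(\alpha n^\nu),\quad n\ge1,\qquad \alpha\neq0,\quad \nu>1,\quad\nu\notin\mathbb N. \tag{M.1}
$$
Its Lyapunov exponent is $L_\lambda(E)=\limsup_n n^{-1}\log\|M_n(E)\|$.

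The second model has a random polynomial phase of degree $d\ge1$:
$$
v_n=f(\phi(n)),\qquad \phi(n)=c_0+c_1n+\dots+c_dn^d,\qquad n\in\mathbb Z, \tag{M.2}
$$
where the $c_j$ are independent and uniform on $\mathbb T$. A shift of $n$ acts on the coefficients by an automorphism of $\mathbb T^{d+1}$, so $(v_n)$ is stationary. Any $d+1$ of the variables $\phi(n)$ are independent and uniform, because a Vandermonde matrix is nonsingular. We put
$$
\gamma^{(d)}_\lambda(E)=\lim_{n\to\infty}\frac1n\,\mathbb E\log\|M_n(E)\|.
$$

The third model is the Anderson model
$$
v_n=f(\phi(n)),\qquad \phi(n)\text{ i.i.d. and uniform on }\mathbb T, \tag{M.3}
$$
which we regard as the case $d=\infty$ of (M.2).

The link between (M.1) and (M.2) is essentially due to Krüger (2010). Appendix A contains a short proof of the form that we need.

**Proposition 2.1.** *Let $d=\lfloor\nu\rfloor$. Then $L_\lambda(E)\le\gamma_\lambda^{(d)}(E)$ for all real $E$, with equality for almost every $E$.*

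## 3 Weak coupling asymptotics

In this section $L_\lambda$ is the exponent of (M.1), $\Gamma$ is defined by (1.2), and $\mathcal E$ is any compact subset of $(-2,2)$.

### 3.1 Exponents below three

**Theorem 3.1.** *Let $\nu\in(1,2)\cup(2,3)$ and $\alpha\ne0$. Then*
$$
\lim_{\lambda\to0}\int_{\mathcal E}\left|\frac{L_\lambda(E)}{\lambda^2}-\frac{\sigma^2}{2(4-E^2)}\right|dE=0 .
$$

We add three comments.

1. For (1.3), the localization length is $(1+o(1))\,4(4-E^2)/\lambda^2$ outside a set of energies in $(-2,2)$ whose measure tends to zero.
2. Exceptional energies can occur. For the cosine and $1<\nu<2$, model (M.2) consists of almost Mathieu operators. For every irrational frequency their spectrum contains $E=0$, and their exponent vanishes there (Bourgain and Jitomirskaya, 2002). Hence $L_\lambda(0)=0$ by Proposition 2.1.
3. The two ranges of $\nu$ give the same constant by different mechanisms. For $\nu<2$ the growth takes place on a fraction of order $\lambda$ of the sites, at a rate of order $\lambda$ (Appendix D). For $\nu>2$ rare stretches are negligible (Lemma B.3).

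### 3.2 Larger exponents

Second order perturbation theory gives only the following weak statement, which is valid for every $d$.

**Proposition 3.1.** *For $1\le d\le\infty$ and $\psi\in C_c^\infty(-2,2)$,*
$$
\int\psi\,\gamma^{(d)}_\lambda\,dE=\lambda^2\int\psi\,\Gamma\,dE+O(\lambda^3).
$$

This allows $\lambda^{-2}\gamma_\lambda^{(d)}$ to oscillate on small energy scales, and even to vanish at most energies. Theorem 3.1 excludes such oscillations for $d\le2$. The next result bounds them for larger $d$.

**Theorem 3.2.** *There are a constant $C$ and a sequence $\delta_d\to0$, depending only on $f$ and $\mathcal E$, such that for every non-integer $\nu>2$ and every $\alpha\neq0$:*

*(i) $L_\lambda(E)\le C\lambda^2$ for all $E\in\mathcal E$;*

*(ii) $\displaystyle\limsup_{\lambda\to0}\int_{\mathcal E}|\lambda^{-2}L_\lambda-\Gamma|\,dE\le\delta_{\lfloor\nu\rfloor}$.*

In (ii) the coupling tends to zero while $\nu$ stays fixed. By (i), the convergence in Theorem 3.1 holds in $L^p(\mathcal E)$ for all $p<\infty$ when $2<\nu<3$.

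### 3.3 Relation to the skew-shift

Let $\ell_\lambda(\beta,E)$ be the Lyapunov exponent of the skew-shift potential $f(x+yn+\beta n^2)$, with $(x,y)$ uniform on $\mathbb T^2$. Then $\gamma^{(2)}_\lambda=\int_0^1\ell_\lambda(\beta,\cdot)\,d\beta$. Theorem 3.1 and Proposition 2.1 therefore give the following result.

**Corollary 3.1.** *As $\lambda\to0$,*
$$
\lambda^{-2}\int_0^1\ell_\lambda(\beta,\cdot)\,d\beta\longrightarrow\Gamma\quad\text{in }L^1(\mathcal E).
$$

## 4 Transfer matrices on the scale of the localization length

Write $E=2\cos\pi\theta$ with $0<\theta<1$, and let $\varepsilon=\lambda/\sqrt{4-E^2}$. For a solution of $Hu=Eu$, define $(p_n,q_n)$ by
$$
u_m=p_ne^{i\pi\theta m}+q_ne^{-i\pi\theta m},\qquad m=n,\ n+1.
$$
The equation becomes $(p_n,q_n)^\top=(\mathbf 1+\varepsilon G_n)(p_{n-1},q_{n-1})^\top$, where
$$
G_n=iv_n\begin{pmatrix}1&e(-n\theta)\\-e(n\theta)&-1\end{pmatrix}. \tag{4.1}
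$$
Each factor $\mathbf 1+\varepsilon G_n$ belongs to $SU(1,1)$. Hence
$$
A_n:=(\mathbf 1+\varepsilon G_n)\cdots(\mathbf 1+\varepsilon G_1)=\begin{pmatrix}a_n&\bar b_n\\ b_n&\bar a_n\end{pmatrix},\qquad|a_n|^2-|b_n|^2=1,
$$
and $1\le|a_n|\le\|A_n\|\le2|a_n|$.

The norms of $A_n$ and $M_n$ agree up to a factor bounded in terms of $E$. Also, $G_{n+m}$ is obtained from $G_n$ by shifting the potential and conjugating with a diagonal unitary matrix that does not depend on $n$. So $\mathbb E\log\|A_n\|$ is subadditive, and for every $N$,
$$
\gamma^{(d)}_\lambda(E)\le\frac{\mathbb E\log|a_N|+\log2}{N}. \tag{4.2}
$$

From now on $N$ is a power of two. We treat $\varepsilon$ and $\theta\in\mathbb T$ as free parameters and define
$$
\Lambda_N(\tau,\theta)=\mathbb E\log|a_N|\qquad\text{for }\varepsilon=\tau/\sqrt N.
$$
The first result is a form of the Szegő–Verblunsky sum rule; cf. Simon (2005).

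**Proposition 4.1.** *For every $d$, we have $\int_0^1\Lambda_N(\tau,\theta)\,d\theta=\tau^2\sigma^2/2+O(\tau^4/N)$.*

The main work is to remove the integral over $\theta$. For $T>0$ put
$$
\Delta_N^{(d)}(T)=\int_0^1\sup_{0\le\tau\le T}\left|\Lambda_N(\tau,\theta)-\frac{\tau^2\sigma^2}{2}\right|d\theta .
$$

**Proposition 4.2.** *For every $T$, we have $\lim_{N\to\infty}\Delta^{(2)}_N(T)=0$.*

**Proposition 4.3.** *For every $T$, we have $\lim_{d\to\infty}\limsup_{N\to\infty}\Delta_N^{(d)}(T)=0$.*

The idea behind Proposition 4.2 is as follows. For a quadratic phase with leading coefficient $\beta$, adding a suitable multiple of $\beta$ to $\theta$ amounts to delaying each harmonic of the potential by a bounded number of sites. This is the familiar Heisenberg symmetry of theta sums. Bounded delays are invisible on the scale $N$, so we get an approximate invariance in $\theta$ which depends on $\beta$. After averaging over $\beta$, only constants survive.

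These propositions and (4.2) bound $\lambda^{-2}\gamma_\lambda^{(d)}$ from above. Proposition 3.1 fixes its integral, which supplies the matching lower bound. For $d=1$ we argue in the opposite direction.

**Proposition 4.4.** *If $E=2\cos\pi\theta$ with $\theta$ irrational, then $\liminf_{\lambda\to0}\lambda^{-2}\gamma^{(1)}_\lambda(E)\ge\Gamma(E)$.*

## 5 Summary

We have compared the sequence $f(\alpha n^\nu)$ with independent noise through the localization length at weak coupling. The conclusions are these.

- For non-integer $\nu\in(1,3)$, the two lengths are asymptotically equal at most energies. No arithmetic condition on $\alpha$ is needed.
- For non-integer $\nu>3$, they agree up to an error that vanishes as $\nu\to\infty$. We have not proved exact agreement for a fixed $\nu>3$. A delay changes a cubic phase by a quadratic term, which a change of $\theta$ cannot absorb.
- For quadratic phases the formula holds on average over the frequency. We make no claim about an individual frequency.

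# Supplemental material

## A Proofs of Propositions 2.1 and 3.1

For model (M.2), define the density of states $\mathcal N_\lambda$ by $\int g\,d\mathcal N_\lambda=\mathbb E\langle\delta_0,g(H)\delta_0\rangle$. We use the Thouless formula
$$
\gamma_\lambda^{(d)}(E)=\int\log|x-E|\,d\mathcal N_\lambda(x).
$$
It holds for bounded ergodic potentials (Craig and Simon, 1983), and for stationary ones by ergodic decomposition. For $\psi\in C_c^\infty(\mathbb R)$, the function $g_\psi(x)=\int\log|x-E|\,\psi(E)\,dE$ is smooth, and
$$
\int\psi\,\gamma_\lambda^{(d)}\,dE=\int g_\psi\,d\mathcal N_\lambda. \tag{A.1}
$$

**Proof of Proposition 2.1.** For fixed $k$, Taylor's formula gives
$$
\alpha(n+k)^\nu=\sum_{j=0}^d\alpha\binom\nu jn^{\nu-j}k^j+o(1).
$$
The vector $\big(\alpha\binom\nu jn^{\nu-j}\big)_{0\le j\le d}$ is equidistributed in $\mathbb T^{d+1}$ (Krüger, 2009, Lemma 2.3). So the Cesàro means of any continuous function of $(v_{n+1},\dots,v_{n+m})$ converge to its expectation under (M.2).

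Cut $M_n$ into blocks of length $m$, use submultiplicativity, and average over the $m$ possible offsets. This gives $L_\lambda(E)\le m^{-1}\mathbb E\log\|M_m(E)\|$ for all $m$. Hence $L_\lambda\le\gamma_\lambda^{(d)}$.

Conversely, $\|M_n(E)\|\ge|\det(E-H_n)|$, where $H_n$ is the restriction of $H$ to $\{1,\dots,n\}$. By the first paragraph, the empirical eigenvalue distribution of $H_n$ converges in moments to $\mathcal N_\lambda$. The functions $n^{-1}\log\|M_n\|$ are locally uniformly bounded. For $\psi\ge0$, Fatou's lemma and (A.1) give
$$
\int\psi L_\lambda\,dE\ge\lim_n\frac1n\operatorname{tr}g_\psi(H_n)=\int\psi\,\gamma_\lambda^{(d)}\,dE .
$$
Thus equality holds almost everywhere. ∎

**Proof of Proposition 3.1.** Let $H_0$ be the operator with $\lambda=0$. The diagonal entries of $e^{itH_0}$ equal the Bessel function $J_0(2t)$. We have $\mathbb Ev_n=0$ and $\mathbb Ev_nv_m=\sigma^2\delta_{nm}$. Duhamel's formula, applied three times, gives
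$$
\mathbb E\langle\delta_0,e^{itH}\delta_0\rangle=J_0(2t)-\lambda^2\sigma^2\int_0^t(t-s)J_0(2s)J_0(2t-2s)\,ds+O(\lambda^3|t|^3).
$$
By the symmetry $s\mapsto t-s$ and the identity $\int_0^tJ_0(s)J_0(t-s)\,ds=\sin t$, the integral equals $t\sin(2t)/4$.

Consequently, for $g(x)=e^{itx}$ the coefficient of $\lambda^2$ is $\frac{\sigma^2}8\big(g'(2)-g'(-2)\big)$. On a fixed neighborhood of the spectra, any smooth $g$ agrees with a function in $C_c^\infty(\mathbb R)$. Fourier inversion therefore yields
$$
\int g\,d\mathcal N_\lambda=\int g\,d\mathcal N_0+\frac{\lambda^2\sigma^2}{8}\big(g'(2)-g'(-2)\big)+O(\lambda^3).
$$
Take $g=g_\psi$. The first term is zero, because the free Lyapunov exponent vanishes on $(-2,2)$. Finally, $g_\psi'(2)-g_\psi'(-2)=\int4\psi(E)(4-E^2)^{-1}dE$. ∎

## B Approximation by block sums

In this appendix $2\le d\le\infty$. No constant depends on $d$, $N$ or $\theta$.

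**Lemma B.1.** *Let $g_1,\dots,g_4$ be centered complex functions on $\mathbb T$, and let $I$ be an interval of integers. Then*
$$
\sum_{n_1,\dots,n_4\in I}\Big|\mathbb E\prod_{j=1}^4g_j(\phi(n_j))\Big|\le4|I|^2\prod_{j=1}^4\|g_j\|_A .
$$

*Proof.* It suffices to take $g_j(x)=e(h_jx)$ with $h_j\ne0$. The expectation vanishes unless
$$
\sum h_j=\sum h_jn_j=\sum h_jn_j^2=0 .
$$
With $m_j=n_j-n_4$, this gives $\sum_{j\le3}h_jm_j=0$ and $\sum_{j\le3}h_jm_j^2=0$. A nondegenerate quadratic form on $\mathbb R^3$ cannot vanish identically on a plane. So $(m_1,m_2,m_3)$ lies on one of at most two lines. Each line has at most $2|I|$ admissible points, and there are $|I|$ choices of $n_4$. ∎

For an interval $I\subset\{1,\dots,N\}$, let $A_I$ be the ordered product of the $\mathbf 1+\varepsilon G_n$ over $n\in I$. Define
$$
X_I=\sum_{n\in I}G_n,\qquad Y_I=\sum_{m,n\in I,\ m<n}G_nG_m,\qquad P_I=\mathbf 1+\varepsilon X_I+\varepsilon^2Y_I .
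$$
Lemma B.1, applied to the matrix entries, gives
$$
\|X_I\|_4\le C\|f\|_A|I|^{1/2},\qquad\|Y_I\|_2\le C\|f\|_A^2|I|. \tag{B.1}
$$

Let $x_I=\varepsilon\|X_I\|+\varepsilon\|Y_I\|^{1/2}$. For a dyadic interval $I$ put
$$
\Omega_I=\sum_{I'\subset I\ \text{dyadic}}\big(|I|/|I'|\big)^{1/4}x_{I'}^3 .
$$
There are $2^k$ intervals $I'$ at depth $k$ in $I$, and $\sum_k2^k2^{k/4}2^{-3k/2}<\infty$. Hence (B.1) implies
$$
\|\Omega_I\|_{4/3}\le C(\varepsilon^2|I|)^{3/2}. \tag{B.2}
$$

The next lemma is deterministic. It is a dyadic version of the basic estimate of rough path theory; see Lyons (1998) and Davie (2008).

**Lemma B.2.** *There is an absolute constant $c>0$ with the following property. If $\Omega_I\le c$, then $\|A_I-P_I\|\le6\Omega_I$, and $\|A_{I'}\|\le4$ for every interval $I'\subset I$.*

*Proof.* Put $y_k=(c\,2^{-k/4})^{1/3}$. Choose $c$ so that $6y_0^2\le1$ and $\exp(3\sum_{k\ge0}y_k)\le2$. Write $R_I=A_I-P_I$, which is zero for singletons. We prove the first claim by induction on $|I|$.

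A dyadic $I'$ at depth $k\ge1$ satisfies $x_{I'}^3\le\Omega_{I'}\le2^{-k/4}\Omega_I\le y_k^3$. By the induction hypothesis $\|R_{I'}\|\le6y_k^3\le y_k$. Therefore
$$
\|P_{I'}\|\le1+3y_k,\qquad\|A_{I'}\|\le1+3y_k. \tag{B.3}
$$

Let $I_1,I_2$ be the left and right halves of a dyadic $I'\subset I$. Then $X_{I'}=X_{I_1}+X_{I_2}$ and $Y_{I'}=Y_{I_1}+Y_{I_2}+X_{I_2}X_{I_1}$. It follows that
$$
R_{I'}=R_{I_2}A_{I_1}+P_{I_2}R_{I_1}+\varepsilon^3(X_{I_2}Y_{I_1}+Y_{I_2}X_{I_1})+\varepsilon^4Y_{I_2}Y_{I_1}.
$$
The terms with $\varepsilon^3$ and $\varepsilon^4$ have total norm at most $3(x_{I_1}^3+x_{I_2}^3)$. Let $\rho_k$ be the sum of the $\|R_{I'}\|$ at depth $k$. By (B.3),
$$
\rho_{k-1}\le(1+3y_k)\rho_k+3\sum_{I'\text{ at depth }k}x_{I'}^3 .
$$
Iterating up from the singletons gives $\|R_I\|=\rho_0\le6\Omega_I$.

Now (B.3) also holds for $k=0$. Every subinterval of $I$ is a disjoint union of dyadic intervals, with at most two at each depth. This gives the second claim. ∎

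For the rest of this appendix $\varepsilon=\tau/\sqrt N$ with $\tau\le T$. Let $B$ be the maximum of $\|A_I\|$ over all intervals $I\subset\{1,\dots,N\}$.

**Lemma B.3.** *We have $\|\log B\|_{4/3}\le C(T)$. In particular $0\le\Lambda_N(\tau,\theta)\le C(T)$.*

*Proof.* Start from $\{1,\dots,N\}$ and bisect intervals until each piece is a singleton or satisfies $\Omega_I\le c$. The number of pieces exceeds the number of bisections by one. It is therefore at most $1+c^{-1}\sum_I\Omega_I$, where the sum runs over all dyadic intervals. By (B.2), this has $L^{4/3}$ norm at most $1+CT^3$.

Any interval meets each piece in a subinterval. The corresponding factor has norm at most $\max(4,\,1+2T\|f\|_A)$, by Lemma B.2 or directly from (4.1). ∎

Let $r\le N$ be a power of two, and let $I_1,\dots,I_r$ be the consecutive dyadic intervals of length $N/r$. Set
$$
Z=\big(N^{-1/2}X_{I_j},\ N^{-1}Y_{I_j}\big)_{1\le j\le r},\qquad P=P_{I_r}\cdots P_{I_1}.
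$$
The entry $P_{11}$ is a polynomial in $(\tau,Z)$ which does not depend on $N$. For $K>0$ define
$$
F_\tau(Z)=\min\big(K,\log^+|P_{11}|\big).
$$

**Lemma B.4.** *For all $T,\eta>0$ there are $r$ and $K$ such that $|\Lambda_N(\tau,\theta)-\mathbb EF_\tau(Z)|\le\eta$ for all $N\ge r$, $\tau\le T$, $\theta\in\mathbb T$ and $2\le d\le\infty$.*

*Proof.* By Lemma B.3, we can choose $K$ so that truncating $\log|a_N|$ at $K$ changes its mean by at most $\eta/2$.

Put $\rho=\sum_j\|R_{I_j}\|$. By (B.2), $\mathbb E\sum_j\Omega_{I_j}\le CT^3r^{-1/2}$. Lemma B.2 then shows that $\rho\to0$ in probability as $r\to\infty$, uniformly in the other parameters. Expanding $P=\prod_j(A_{I_j}-R_{I_j})$ gives
$$
\|P-A_N\|\le B\,(e^{B\rho}-1).
$$
The variables $B$ are tight, so this also tends to zero in probability, uniformly. It remains to note that $\min(K,\log^+|\cdot|)$ is bounded and Lipschitz, and that $|a_N|\ge1$. ∎

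For fixed $r$ and $K$, the function $F$ is bounded and continuous in $(\tau,Z)$, and $Z$ is bounded in $L^2$ by (B.1). Consequently
$$
\mathbb E|F_\tau(Z)-F_{\tau'}(Z')|\to0\quad\text{uniformly as}\quad|\tau-\tau'|+\|Z-Z'\|_2\to0. \tag{B.4}
$$
The same is true with any $L^2$-bounded family in place of $Z$.

## C Proofs of the results of Sections 3 and 4

**Proof of Proposition 4.1.** Put $z=e(-\theta)$ and $\zeta_n=z^nb_{n-1}/a_{n-1}$. Then $\zeta_1=0$, and (4.1) gives
$$
\frac{a_n}{a_{n-1}}=1+i\varepsilon v_n(1+\zeta_n),\qquad
\zeta_{n+1}=z\,\frac{\zeta_n-i\varepsilon v_n(1+\zeta_n)}{1+i\varepsilon v_n(1+\zeta_n)}. \tag{C.1}
$$
The last fraction is an automorphism of the unit disc applied to $\zeta_n$. By induction, $\zeta_n$ extends analytically to $|z|\le1$, has modulus less than one there, and vanishes at $z=0$. Hence $a_n/a_{n-1}$ is analytic and has no zeros in $|z|\le1$. The mean value property gives
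$$
\int_0^1\log|a_N|\,d\theta=\frac12\sum_{n=1}^N\log(1+\varepsilon^2v_n^2).
$$
Now take expectations. ∎

**Proof of Proposition 4.2.** Write $\phi(n)=x+yn+\beta n^2$. By Lemma B.4 and (B.4), the supremum over $\tau$ can be replaced by a maximum over a finite grid, with an arbitrarily small error. So we fix $\tau$.

Given $\eta>0$, take $r$ and $K$ from Lemma B.4. In the definition of $Z$, replace $f$ by its Fourier partial sum over $|h|\le h_0$. By Lemma B.1 and (B.4), for large $h_0$ we still have
$$
|\Lambda_N(\tau,\theta)-\mathbb EF_\tau(Z)|\le2\eta\qquad\text{for all }\theta\text{ and }N\ge r. \tag{C.2}
$$
Below, $v_n$ is the truncated potential and $D=h_0!$. Constants may depend on $r$, $K$ and $h_0$.

*Step 1: an auxiliary phase.* For $\xi\in\mathbb T$ define
$$
w_n(\theta,\xi)=\sum_{0<|h|\le h_0}f_h\,e\Big(h\phi(n)+n\theta+\frac Dh\xi\Big),\qquad
G_n(\theta,\xi)=i\begin{pmatrix}v_n&\bar w_n\\-w_n&-v_n\end{pmatrix}.
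$$
For $\xi=0$ this is (4.1). Let $Z(\theta,\xi)$ be the vector $Z$ formed from these matrices.

Use indices $c=(h,j)$ with $0<|h|\le h_0$ and $j\in\{-1,0,1\}$. Then
$$
G_n(\theta,\xi)=\sum_cW_c(\xi)\,z_c(n),\qquad z_c(n)=e\big(h\phi(n)+jn\theta\big),
$$
where the matrices $W_c(\xi)$ are nonrandom and smooth in $\xi$. By Lemma B.1, uniformly in $N$ and $\theta$,
$$
\|Z(\theta,\xi)\|_2\le C,\qquad\|Z(\theta,\xi)-Z(\theta,0)\|_2\le C|\xi|. \tag{C.3}
$$
Define
$$
g_N(\beta,\theta,\xi)=\int_{\mathbb T^2}F_\tau(Z(\theta,\xi))\,dx\,dy,
$$
and consider the measure preserving map of $\mathbb T^3$
$$
\Phi(\beta,\theta,\xi)=(\beta,\theta',\xi'):=(\beta,\ \theta+2D\beta,\ \xi+\theta+D\beta).
$$

*Step 2: approximate invariance.* We claim that
$$
\|g_N\circ\Phi-g_N\|_{L^2(\mathbb T^3)}\to0. \tag{C.4}
$$
For the integer $s=D/h$, expanding the square gives
$$
h\phi(n)+n\theta'+s\xi'=h\phi(n+s)+(n+s)\theta+s\xi-Dy .
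$$
The last term is the same for all $h$. With $U=\operatorname{diag}(1,e(Dy))$ and $s_c=jD/h$, we obtain
$$
UG_n(\theta',\xi')U^{-1}=\sum_cW_c(\xi)\,z_c(n+s_c). \tag{C.5}
$$
Conjugation by $U$ does not change $P_{11}$. Hence $F_\tau(Z(\theta',\xi'))=F_\tau(Z')$, where $Z'$ is formed from the matrices (C.5).

We compare $Z'$ with $Z(\theta,\xi)$ in $L^2$, integrating over all of $x,y,\beta,\theta,\xi$. The sums $X_I$ differ by $O(1)$ boundary terms.

In $Y_I$, a pair $(c,c')$ contributes the sum of $z_c(n)z_{c'}(m)$ over the triangle
$$
\{(n,m):\ n\le\max I,\quad m\ge\min I,\quad n-m\ge1\}.
$$
Passing to (C.5) moves the three bounds by $s_c$, $s_{c'}$ and $s_c-s_{c'}$, respectively. The difference is therefore a signed sum over $O(1)$ segments of length $O(N)$. Each segment is horizontal, vertical or diagonal, and diagonal ones occur only when $s_c\ne s_{c'}$.

Each term $z_c(n)z_{c'}(m)$ is a character of $(x,y,\beta,\theta)\in\mathbb T^4$. Its frequency in $(y,\theta)$ is $nc+mc'$. These frequencies are distinct along a horizontal or vertical segment, because $c,c'\neq0$. They are also distinct along a diagonal segment: since $s_{-c}=s_c$, the condition $s_c\neq s_{c'}$ implies $c+c'\ne0$. So each segment sum has $L^2$ norm $O(\sqrt N)$.

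It follows that $\|Z'-Z(\theta,\xi)\|_2=O(N^{-1/2})$. Now (C.4) follows from (B.4) and the boundedness of $F_\tau$.

*Step 3: averaging over $\beta$.* Let $\chi(\theta,\xi)$ have mean zero and $\|\chi\|_2=1$, and view it as a function on $\mathbb T^3$. By induction,
$$
\Phi^m(\beta,\theta,\xi)=(\beta,\ \theta+2mD\beta,\ \xi+m\theta+m^2D\beta).
$$
Thus composition with $\Phi^m$ sends the character $e(k\theta+l\xi)$ to
$$
e\big((k+lm)\theta+l\xi+Dm(2k+lm)\beta\big).
$$
For $m\neq0$, the integral over $\beta$ vanishes unless $k=-lm/2$. Since $\hat\chi(0,0)=0$, only $l\ne0$ contributes. Put $\hat\chi=0$ at non-integer arguments. The Cauchy–Schwarz inequality gives
$$
\sum_{m\ne0}|\langle\chi\circ\Phi^m,\chi\rangle|\le\sum_{l\neq0}\sum_{m}|\hat\chi(-lm/2,l)|\,|\hat\chi(lm/2,l)|\le1 .
$$
Therefore $\big\|M^{-1}\sum_{m=0}^{M-1}\chi\circ\Phi^m\big\|_2^2\le2/M$ for every $M\ge1$.

Average the identity $\langle g_N,\chi\rangle=\langle g_N\circ\Phi^m,\chi\circ\Phi^m\rangle$ over $0\le m<M$. This yields
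$$
|\langle g_N,\chi\rangle|\le K\sqrt{2/M}+M\|g_N\circ\Phi-g_N\|_2 ,
$$
uniformly in $\chi$. Let $\bar g_N(\theta,\xi)=\int g_N\,d\beta$, and let $\kappa_N$ be the mean of $g_N$. By (C.4), letting first $N\to\infty$ and then $M\to\infty$, we get
$$
\|\bar g_N-\kappa_N\|_{L^2(\mathbb T^2)}\to0. \tag{C.6}
$$

*Step 4: return to $\xi=0$.* By (C.3) and (B.4), we have $|\bar g_N(\theta,\xi)-\bar g_N(\theta,0)|\le\omega(\delta)$ for $0\le\xi\le\delta$. Here $\omega(\delta)\to0$ as $\delta\to0$, independently of $N$ and $\theta$. Averaging over $\xi\in[0,\delta]$ gives
$$
\int_0^1|\bar g_N(\theta,0)-\kappa_N|\,d\theta\le\omega(\delta)+\delta^{-1/2}\|\bar g_N-\kappa_N\|_2 .
$$
By (C.6), the left side tends to zero.

Since $\bar g_N(\theta,0)=\mathbb EF_\tau(Z)$, (C.2) gives $\limsup_N\int|\Lambda_N-\kappa_N|\,d\theta\le2\eta$. Proposition 4.1 then forces $\limsup_N|\kappa_N-\tau^2\sigma^2/2|\le2\eta$. As $\eta$ was arbitrary, the proof is complete. ∎

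**Proof of Proposition 4.3.** For $d=\infty$ we follow the argument of Pastur and Figotin (1992). In (C.1), $\zeta_n$ is independent of $v_n$ and $|\zeta_n|<1$. Expanding the logarithm gives
$$
\Lambda_N(\tau,\theta)=\frac{\varepsilon^2\sigma^2}{2}\sum_{n=1}^N\operatorname{Re}\mathbb E(1+\zeta_n)^2+O(N\varepsilon^3).
$$
Also $\zeta_{n+1}=z\zeta_n+O(\varepsilon)$. Summation gives $(1-z^j)\sum_{n\le N}\zeta_n^j=O(1+N\varepsilon)$ for $j=1,2$. So $\Lambda_N\to\tau^2\sigma^2/2$ uniformly in $\tau\le T$ whenever $z^2\ne1$. By Lemma B.3 and dominated convergence, $\Delta_N^{(\infty)}(T)\to0$.

By Lemma B.4, it remains to prove the following for fixed $r$ and $K$. Along any sequence of parameters $(d,N,\tau,\theta)$ with $d\to\infty$, $N\ge r$ and $\tau\le T$,
$$
\mathbb EF_\tau(Z^{(d)})-\mathbb EF_\tau(Z^{(\infty)})\to0. \tag{C.7}
$$
Here the superscript indicates the model.

The coordinates of $Z^{(\infty)}$ are linear forms or off-diagonal quadratic forms in bounded, centered, independent variables. Their coefficients are bounded in $\ell^2$. By the inequalities of Hoeffding and Hanson–Wright (Rudelson and Vershynin, 2013), they have uniformly exponential tails. Passing to a subsequence, we may assume that $\tau$ converges and that $Z^{(\infty)}$ converges, with all moments, to a law determined by its moments.

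In model (M.2), any $d+1$ of the $v_n$ are independent. So the joint moments of the real and imaginary parts of $Z^{(d)}$ agree with those of $Z^{(\infty)}$ up to order $(d+1)/2$. By the method of moments, $Z^{(d)}$ has the same limit law. This proves (C.7). ∎

**Proof of Theorems 3.1 and 3.2.** By Proposition 2.1, we may replace $L_\lambda$ by $\gamma_\lambda^{(d)}$ with $d=\lfloor\nu\rfloor$. Put $u_\lambda=\lambda^{-2}\gamma_\lambda^{(d)}-\Gamma$. Choose $\psi\in C_c^\infty(-2,2)$ with $0\le\psi\le1$ and $\psi=1$ on $\mathcal E$. By Proposition 3.1,
$$
\int\psi|u_\lambda|=2\int\psi\,u_\lambda^++O(\lambda)=2\int\psi\,u_\lambda^-+O(\lambda). \tag{C.8}
$$

Let $d=1$. Then $0\le u_\lambda^-\le\Gamma$, and $u_\lambda^-\to0$ almost everywhere by Proposition 4.4. Dominated convergence proves Theorem 3.1 for $1<\nu<2$.

Let $d\ge2$ and $Q\ge1$. Choose $N$ with $Q\le N\lambda^2<2Q$. On the support of $\psi$, the number $\tau=\varepsilon\sqrt N$ is at most some $T=T(Q,\psi)$. Moreover $\tau^2\sigma^2/2=N\lambda^2\Gamma(E)$. So (4.2) gives
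$$
u_\lambda(E)\le\frac{\log2+|\Lambda_N(\tau,\theta)-\tau^2\sigma^2/2|}{Q}.
$$
With $Q=1$ and Lemma B.3, this proves Theorem 3.2(i).

Since $|dE/d\theta|\le2\pi$, (C.8) now yields
$$
\delta_d:=\limsup_{\lambda\to0}\int\psi|u_\lambda|\le\frac{8\log2}{Q}+4\pi\limsup_{N\to\infty}\Delta_N^{(d)}(T).
$$
Here $Q$ is arbitrary. Proposition 4.2 gives $\delta_2=0$, which completes Theorem 3.1. Proposition 4.3 gives $\delta_d\to0$, which is Theorem 3.2(ii). ∎

## D Resonant frequencies for linear phases

We bound the contribution of the first order spectral gaps of the quasi-periodic operators. This is the mechanism considered by Thouless (1988), and the local approximation by quasi-periodic operators is also the basis of Bourgain (2000).

**Proof of Proposition 4.4.** Write $\phi(n)=x+n\beta$. Then $\gamma_\lambda^{(1)}(E)=\int_0^1\ell(\beta)\,d\beta$, where
$$
\ell(\beta)=\lim_n\frac1n\int_0^1\log\|A_n\|\,dx\ge0 .
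$$
For each $h\ne0$, the equation $h\beta_0+\theta=0$ has $|h|$ solutions $\beta_0\in\mathbb T$. They are irrational because $\theta$ is. For the same reason, different values of $h$ give different solutions.

Fix such a pair $(h,\beta_0)$ and a real $s$ with $\pi|hs|<|f_h|$. Put $\beta=\beta_0+\varepsilon s$ and $\mu=\sqrt{|f_h|^2-\pi^2h^2s^2}$. We claim that
$$
\liminf_{\varepsilon\to0}\varepsilon^{-1}\ell(\beta)\ge\mu. \tag{D.1}
$$

Let $U_n=\operatorname{diag}(e^{it_n},e^{-it_n})$ with $t_n=\pi h(x+\varepsilon sn)$. Since $e^{2it_n}e(-n\theta)=e(h\phi(n))$, we have
$$
U_n(\mathbf 1+\varepsilon G_n)U_{n-1}^{-1}=\mathbf 1+\varepsilon S(\phi(n))+O(\varepsilon^2),
$$
where
$$
S(x)=i\begin{pmatrix}\pi hs+f(x)&f(x)e(hx)\\-f(x)e(-hx)&-\pi hs-f(x)\end{pmatrix},\qquad
\bar S:=\int_0^1S=i\begin{pmatrix}\pi hs&\bar f_h\\-f_h&-\pi hs\end{pmatrix}.
$$
The eigenvalues of $\bar S$ are $\pm\mu$.

Let $0<\delta<\mu/2$. The rotation by $\beta_0$ is uniquely ergodic. So for a large fixed $m$, the averages of $S$ over $m$ consecutive points of any orbit are uniformly close to $\bar S$. By continuity, this remains true for the rotation by $\beta$ when $\varepsilon$ is small. In an eigenbasis of $\bar S$, every product of $m$ consecutive conjugated factors then has the form
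$$
\mathbf 1+\varepsilon m\big(\operatorname{diag}(\mu,-\mu)+W\big),\qquad|W_{ij}|\le\delta .
$$
If $|z_2|\le|z_1|$, the image $(z_1',z_2')$ under this matrix satisfies
$$
|z_1'|\ge\big(1+\varepsilon m(\mu-2\delta)\big)|z_1|,\qquad|z_2'|\le\big(1-\varepsilon m(\mu-2\delta)\big)|z_1|.
$$
Thus the cone $|z_2|\le|z_1|$ is invariant, and $\ell(\beta)\ge m^{-1}\log\big(1+\varepsilon m(\mu-2\delta)\big)$. Letting $\varepsilon\to0$ and then $\delta\to0$ proves (D.1).

For $|h|\le h_0$ and small $\varepsilon$, the intervals $\{\beta_0+\varepsilon s:\pi|hs|<|f_h|\}$ are disjoint. Fatou's lemma and (D.1) give
$$
\liminf_{\varepsilon\to0}\frac{\gamma^{(1)}_\lambda(E)}{\varepsilon^2}\ge\sum_{0<|h|\le h_0}|h|\int\sqrt{\big(|f_h|^2-\pi^2h^2s^2\big)^+}\,ds=\frac12\sum_{0<|h|\le h_0}|f_h|^2 .
$$
Let $h_0\to\infty$ and recall that $\varepsilon^2=\lambda^2/(4-E^2)$. ∎
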